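# Robust Multidimensional Scaling in Fixed Dimension by an Efficient Approximation Scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of placing $n$ points in $\mathbb R^k$ so that their distances fit given dissimilarities under the loss $\sum_{i<j}\big|\|y_i-y_j\|-d_{ij}\big|^p$. The case $p=1$ is the standard robust form of multidimensional scaling. For every fixed $k$ and every $1\le p<2$, we give a randomized $(1+\varepsilon)$-approximation algorithm. Its running time is $2^{{\rm poly}(1/\varepsilon)}(nW)^C$ when the dissimilarities are integers bounded by $W$, where $C$ does not depend on $\varepsilon$. The algorithm repeatedly improves a current embedding by fitting local rigid motions and isolating the points that do not follow them. The range of $p$ cannot be extended to least squares: for $p=2$ and $k\ge4$, the same guarantee would solve 3SAT with $N$ clauses in randomized time $2^{O(N^{1-\beta})}$ for some $\beta>0$.

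## 1 Introduction

Many datasets record only how dissimilar their objects are. Examples include similarity judgements in psychometrics, range measurements between sensors, and shortest-path distances in networks. *Multidimensional scaling* (MDS) represents such data by points in a low-dimensional Euclidean space (Torgerson, 1952; Kruskal, 1964). Its best-known criterion is the sum of squared errors in the distances. Since a few gross errors can dominate that sum, Cayton and Dasgupta (2006) advocated the sum of absolute errors.

However, little is known about minimizing either criterion in a prescribed dimension. Both problems are NP-hard on the line (Cayton and Dasgupta, 2006). For the line, Dhamdhere (2004) gave an $O(\log n)$-approximation and asked for a polynomial-time approximation scheme. Anderson et al. (2025) obtained additive error $\varepsilon\sum d_{ij}^2$ for least squares in any fixed dimension, and reported that no efficient approximation algorithm was previously known for $k>1$. An additive guarantee says little when the data admit a good fit. Very recently, Bhore et al. (2026) and Fan (2026) gave multiplicative schemes for the *number* of violated distances, a loss that ignores the size of the errors. Guarantees for the related Kamada–Kawai objective appear in Demaine et al. (2021) and Bakshi et al. (2023).

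In this paper, we obtain a multiplicative scheme for the sum of absolute errors, and for every power $p<2$. The main obstacle is that two good embeddings need not be close. If the points lie near a hyperplane, many small groups of them can be reflected across it independently and at little cost.

Our algorithm therefore compares the unknown optimum with the current embedding at every scale. It partitions the current embedding into nested boxes and guesses one rigid motion per box. Points far from the guessed position are treated as outliers and receive a separate penalty. The interaction between the two halves of a box is replaced by a *field*, a function that acts on each point separately. Finally, the fields of many consecutive levels are compressed, which removes $\varepsilon$ from the exponent of the running time.

### 1.1 Our Contributions

We give an efficient approximation scheme for every $p\in[1,2)$ and every fixed dimension. It answers the approximation-scheme question for these losses when the entries are polynomially bounded integers. To our knowledge, no constant-factor approximation had been published even for such inputs. Table 1 compares the results.

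| Method | Loss | Dimension | Guarantee |
|---|---|---|---|
| Dhamdhere (2004) | $p\ge1$ | $1$ | $O(\log n)\,{\rm OPT}$ |
| Anderson et al. (2025) | $p=2$ | fixed | ${\rm OPT}+\varepsilon\sum d_{ij}^2$ |
| Bhore et al. (2026), Fan (2026) | number of violations | fixed | $(1+\varepsilon){\rm OPT}$ |
| **This paper** | $1\le p<2$ | fixed | $(1+\varepsilon){\rm OPT}$ |

*Table 1: Related guarantees. Our running time is polynomial in the largest entry $W$, whereas the other methods are polynomial in $\log W$.*

We also show that least squares behaves differently. A reduction from Max-Cut rules out our running time for $p=2$ and $k\ge4$, unless 3SAT has an algorithm with sublinear exponent.

Several ingredients come from other settings:

- Random partitions follow Arora (1998).
- Fields adapt the sequential best responses of Goldreich et al. (1998) and the low-rank approximations of Frieze and Kannan (1999).
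- The outlier analysis is a discrete form of Lipschitz truncation, as used in geometric rigidity by Friesecke et al. (2002).
- Slowly varying error budgets imitate the frequency envelopes of Tao (2001).
- Compression combines Maurey's sampling argument (Pisier, 1981) with sensitivity sampling (Langberg and Schulman, 2010).

### 1.2 Notations and Preliminaries

Both $\|\cdot\|$ and $|\cdot|$ denote Euclidean norms, the latter for coefficient vectors. For a set, $|\cdot|$ is its cardinality. The letters $c,C$ denote positive constants that may change from line to line. They depend only on $k$ and $p$ unless stated otherwise. A *motion* is an isometry of $\mathbb R^k$, with reflections allowed. A function of several points is *additive* if it is a sum of functions of single points. We use the real-arithmetic model, with powers, eigendecompositions and uniform random numbers available.

We will often use the identity
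$$\|a-b\|^2=\|a-b'\|^2+\|a'-b\|^2-\|a'-b'\|^2-2\langle a-a',b-b'\rangle. \tag{1.1}$$
Every $m$-dimensional space of functions on a finite set has a *well-conditioned basis* $f=(f_1,\dots,f_m)$, meaning that
$$|\gamma|\le\Big\|\sum\nolimits_a\gamma_af_a\Big\|_{\ell_p}\le C_{m,p}|\gamma|\quad\text{for all }\gamma\in\mathbb R^m. \tag{1.2}$$
Such a basis can be computed in polynomial time (Dasgupta et al., 2009).

## 2 Robust Distance Fitting Model

We observe $d_{ij}=d_{ji}\ge0$ for distinct $i,j\in[n]$. No triangle inequality is assumed. For a configuration $y\in(\mathbb R^k)^n$, define
$$c_{ij}(y_i,y_j):=\big|\|y_i-y_j\|-d_{ij}\big|^p,\qquad S(y):=\sum_{i<j}c_{ij}(y_i,y_j),\qquad {\rm OPT}:=\min_yS(y).$$
For $v\subset[n]$, write $S_v$ for the loss restricted to pairs inside $v$.

**Example 2.1** (Corrupted measurements). Suppose that $d_{ij}=\|x_i^*-x_j^*\|+\xi_{ij}$ with arbitrary errors $\xi_{ij}$, and take $p=1$. The distances of any $(1+\varepsilon)$-approximate minimizer differ from the true ones by at most $(2+\varepsilon)\sum_{i<j}|\xi_{ij}|$ in total.

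**Example 2.2** (Graph drawing). The shortest-path distances of a connected unweighted graph are integers at most $n$. On such inputs, our running time is $2^{{\rm poly}(1/\varepsilon)}n^C$.

## 3 Estimating by Recursive Improvement

Fix $1\le p<2$ and rescale so that $\max d_{ij}=1$. This section describes one improvement step. Its parameters are an accuracy $\eta\in(0,1/2)$ and an integer $M\ge\max\{n,C\}$. Its input is a configuration $z$ with $S(z)\le n^2$.

All distances in $z$ are at most $M^3$. We translate $z$ and move each point by at most $CM^{-9}$, so that the $z_i$ become distinct points of the grid
$$\mathbb Y:=M^{-10}\mathbb Z^k\cap[-2M^3,2M^3]^k.$$
This changes $S(z)$ by at most $CM^{-5}$. Put $s_{ij}:=\|z_i-z_j\|$ and $a_{ij}:=d_{ij}-s_{ij}$. Let $\mathbb G$ be a net of the motions with translation at most $M^4$. Its mesh is a sufficiently small inverse power of $M$, so $|\mathbb G|\le M^C$.

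### 3.1 Random Partition

We build a binary tree of boxes, starting from $[-2M^3,2M^3]^k$. A node $v$ is identified with the set of indices $i$ whose $z_i$ lies in its box. Let $s_v$ be the longest side of the box. Nodes with one point are leaves, and empty nodes are discarded.

At an internal node $v$, take a basis $f$ as in (1.2) for the affine functions restricted to $\{z_i:i\in v\}$. Set $\nu_i:=|f(z_i)|^p$. For every affine function $\ell$,
$$|\ell(z_i)|^p\le\nu_i\sum_{j\in v}|\ell(z_j)|^p,\qquad \nu_i\ge1/|v|,\qquad\sum_{i\in v}\nu_i\le C. \tag{3.1}$$

We cut the box perpendicularly to a longest side. Let $\alpha_i$ be the distance from $z_i$ to the cut. The position of the cut is uniform among those positions in the middle third that satisfy
$$\sum_{i\in v:\ \alpha_i\le r}\nu_i\le Cr/s_v\quad\text{for all }r>0. \tag{3.2}$$
By the weak-type Hardy–Littlewood maximal inequality, these positions fill at least half of the middle third when $C$ is large. Hence the cut has density at most $6/s_v$, given the box.

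Along any path, $s_v$ decreases by at most a factor $3$ in one step and by at least a factor $3/2$ in $k$ steps. Thus the depth is at most $C\log M$, and sums of powers of $s_v$ along a path behave as geometric series.

### 3.2 Frames and Outliers

Let $v$ have children $A$ and $B$, and write $s=s_v$. A *frame* at $v$ is a motion $g$. We measure deviations from it by
$$Q_i(y_i,g):=\sum_{j\in v}\big|\|y_i-gz_j\|^2-s_{ij}^2\big|^p,\qquad Q_v(y,g):=\sum_{i\in v}Q_i(y_i,g).$$
For two motions, put $Q_v(h,g):=Q_v(hz,g)$, which is symmetric in $h$ and $g$.

Write $\delta_i:=y_i-gz_i$. We call $y_i$ an *outlier* if $\|\delta_i\|>Ks$, where $K\ge1$ is a constant fixed in Section 6.1. For $i\in A$, define
$$(T_i^0,\,T_i^1,\,T_i):=\begin{cases}\big(s^{-p}Q_i,\ 0,\ s^{-p}Q_i\big),&\text{if $y_i$ is not an outlier},\\[2pt] \big(0,\ \|\delta_i\|^p,\ |v|s^p+|B|\,\|\delta_i\|^p\big),&\text{if $y_i$ is an outlier}.\end{cases}$$
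Also put $T(y_A):=\sum_{i\in A}T_i$ and $\mu_i:=\nu_i+1/|A|$. The definitions for $B$ are symmetric.

A pair in $A\times B$ is *close* if $s_{ij}<\eta s$, and *far* otherwise. Let $n_i$ be the number of close pairs containing $i$. For a large constant $C_0$, set
$$\beta_i:=(s/\alpha_i)^{p/2}\,\mathbf 1(\alpha_i<\eta s),\qquad U^{\rm c}(y):=C_0\sum_{i\in v}\big(\beta_iT_i^0+n_iT_i^1\big).$$

**Lemma 3.1.** *For all $y$, we have $\sum_{\rm close}c_{ij}(y_i,y_j)\le U^{\rm c}(y)+C\sum_{\rm close}|a_{ij}|^p$.*

For a far pair, define the *interaction* $I_{ij}$ by
$$c_{ij}(y_i,y_j)=c_{ij}(y_i,gz_j)+c_{ij}(gz_i,y_j)-|a_{ij}|^p+I_{ij}(y_i,y_j).$$
Summing over the far pairs gives $U^{\rm f}(y)+I(y_A,y_B)$, where $U^{\rm f}$ is additive and $I=\sum_{\rm far}I_{ij}$. At a node with only one child, we take $U^{\rm f}$, $U^{\rm c}$, $I$, $T$, $\mu$ and the fields below to be zero.

### 3.3 Fields and Their Compression

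The next lemma replaces the interaction by an additive function drawn from a short list.

**Lemma 3.2.** *There are $b\le\eta^{-C}$ and $\lambda_1\le b$ with the following property. Given a frame and a positive number $e\ge\sum_{\rm far}|a_{ij}|^p$, one can compute in time $2^bM^C$ a list of at most $2^b$ additive functions $\phi=\sum_{j\in B}\phi_j$, called fields, such that:*

*(a) $|\phi_j|\le b\mu_je$, and $\phi_j$ is constant on each cell of an arrangement of at most $b$ spheres and hyperplanes.*

*(b) For every $y_A\in\mathbb Y^A$, there are a field $\phi$ and $\lambda\in\{\eta,\lambda_1\}$ such that $\psi:=\phi+\lambda T$ satisfies*
$$I(y_A,y_B)-I(y_A,x_B)+\tfrac\eta2T(y_B)\le\psi(y_B)-\psi(x_B)+2\eta e+\tfrac\eta2T(y_A) \tag{3.3}$$
*for all $y_B,x_B\in\mathbb Y^B$ with $T(x_B)\le e$.*

*The same holds with $A$ and $B$ exchanged.*

Recording one field per level would take $b$ bits per level and put $\eta$ in the exponent of $M$. The following lemma reduces this to one bit per level.

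**Lemma 3.3.** *There is $L\le\eta^{-C}$ with the following property. Let $w$ be a node. For each of its $L$ nearest proper ancestors, indexed by $t$, fix a frame and a number $e_t$ as in Lemma 3.2. One can compute a list of at most $2^L$ additive functions on $w$ such that, for any fields $\phi_1,\dots,\phi_L$ of these ancestors on the sides containing $w$, some $\chi$ in the list satisfies*
$$\sum_{i\in w}\sup_{y_i\in\mathbb Y}\Big|\chi_i(y_i)-\sum_t\phi_{t,i}(y_i)\Big|\le\eta\sum_{i\in w}\sum_t\mu_{t,i}e_t. \tag{3.4}$$

*Final algorithm.* At each internal node we guess a frame $g_v$ and a *budget* $e_v\ge\sum_{A\times B}|a_{ij}|^p$. Lemma 3.2 is then applied with $e=C_1e_v$.

At the root, every $g_v\in\mathbb G$ and every power of two $e_v\in[M^{-30},M^C]$ is admissible. At a node $v$ with parent $u$, we require $e_v/e_u\in\{1/4,1/2,1,2,4\}$. Put $f_v:=\min\{e_v,|v|^2s_v^p\}$. The admissible frames form a fixed maximal subset of
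$$\{h\in\mathbb G:\ Q_v(h,g_u)\le C_2s_v^pf_v\} \tag{3.5}$$
whose distinct members satisfy $Q_v(h,h')>s_v^pf_v$. By Lemma 7.3, there are at most $C$ of them. The constants $C_1,C_2$ are fixed in Section 6.1.

A *state* at $v$ records the frame, budget, coefficient $\lambda$ and field chosen at each proper ancestor. Each completed group of $L$ fields is stored as a single function from Lemma 3.3. The state defines an additive *potential* $U$ on $v$. It is the sum of the functions $U^{\rm f}+U^{\rm c}+\lambda T$ of the ancestors and of the stored fields, all restricted to $v$.

**Algorithm 1: Solve$(v,\text{state})$, with results stored and reused**

1. If $v=\{i\}$, return a minimizer of $U$ over $\mathbb Y$.
2. For each admissible $(g_v,e_v)$ and each choice of $(\phi,\lambda)$ for each child:
   - Extend the state to each child.
   - If the depth of the children is a multiple of $L$, replace the last $L$ fields of each child by the listed function minimizing the left side of (3.4).
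   - Call Solve on each child and join the outputs into one candidate.
3. Return the candidate with the smallest value of $S_v+U$.

## 4 General Approximation Guarantees

We first describe one improvement step.

**Theorem 4.1.** *Let $1\le p<2$. Called at the root with the empty state, Algorithm 1 runs in time $2^{\eta^{-C}}M^C$. Its output $y$ satisfies*
$$\mathbb E\,S(y)\le{\rm OPT}+C\eta^{1-p/2}\big({\rm OPT}+S(z)\big)+1/M.$$

The excess loss thus contracts linearly until it is a small fraction of the optimum. No special initialization is needed.

**Theorem 4.2.** *Fix $k\ge1$ and $1\le p<2$. For all dissimilarities and all $\varepsilon,\delta\in(0,1/2)$, a randomized algorithm running in time $2^{\varepsilon^{-C}}(n/\delta)^C$ returns, with probability at least $3/4$, a configuration $y$ with*
$$S(y)\le(1+\varepsilon){\rm OPT}+\delta\max\nolimits_{i,j}d_{ij}^p.$$

**Corollary 4.3.** *If the dissimilarities are integers in $[0,W]$, a configuration with $S(y)\le(1+\varepsilon){\rm OPT}$ can be found with probability at least $3/4$ in time $2^{\varepsilon^{-C}}(nW)^C$.*

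*Remarks on the conditions of Theorem 4.2.* No noise model, separation or general position is assumed. The restriction $p<2$ enters through $\mathbb E\beta_i\le C\eta^{1-p/2}$, which makes close pairs inexpensive. The constants are large, and we do not propose the algorithm for practical use. We do not obtain a running time polynomial in $\log W$.

*Comparison with existing literature.* The additive error in Anderson et al. (2025) is an arbitrarily small constant fraction of the size of the data. In Theorem 4.2, it can be an inverse polynomial at polynomial cost, and this is what allows a purely multiplicative guarantee. Their loss is $p=2$, which we examine next.

## 5 When the Loss is Quadratic

In this section $p=2$, and constants depend on $k$, $D$ and $\gamma$.

**Theorem 5.1.** *Fix $k\ge4$, an integer $D$ and $\gamma>0$. There is a randomized reduction with the following behavior. Its input is a graph with $N\ge C$ vertices and maximum degree at most $D$, together with an integer $\ell\in[\log_2N,N]$. In time $2^{C\ell}$, it outputs integer dissimilarities with $n,W\le2^{C\ell}$. With probability at least $0.9$, the loss of any $(1+c\ell/N)$-approximate configuration determines the maximum cut of the graph to within $\gamma N$.*

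**Corollary 5.2.** *Let $p=2$ and $k\ge4$.*

*(a) If the conclusion of Corollary 4.3 holds, then for some $\beta>0$, 3SAT with $N$ clauses has a randomized algorithm with running time $2^{O(N^{1-\beta})}$.*

*(b) If it holds with any function of $\varepsilon$ in place of $2^{\varepsilon^{-C}}$, then the randomized Gap Exponential Time Hypothesis (Dinur, 2016; Manurangsi and Raghavendra, 2017) fails.*

Refutations of the Exponential Time Hypothesis have recently been claimed; see the discussion in Bartlmae (2026). We therefore regard (a), which needs a weaker hardness assumption, as the main consequence. Neither statement excludes a least-squares scheme whose exponent grows with $1/\varepsilon$.

---

# Supplementary Material

## 6 Proofs of Theorems

### 6.1 Proof of Theorem 4.1

Translate an optimal configuration and round it to $x\in\mathbb Y^n$, so that $S(x)\le{\rm OPT}+CM^{-5}$. Put
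$$\Delta_{ij}:=\|x_i-x_j\|-s_{ij},\qquad E_i:=\sum_j|\Delta_{ij}|^p,\qquad \mathcal E:=S(x)+S(z)+M^{-20}.$$
Then $\sum_iE_i\le C\mathcal E$.

**Step 1: locating the outliers of $x$.** Let $N_i(r):=\{j:s_{ij}<\sqrt k\,r\}$ and
$$H_i:=\sup\{r\ge0:\ r^p|N_i(r)|\le E_i\}.$$
By left continuity, $H_i^p|N_i(H_i)|\le E_i$. Moreover,
$$i\in v\ \text{ and }\ H_i>s_v\quad\Longrightarrow\quad v\subset N_i(H_i). \tag{6.1}$$

Take any $r>\max\{H_i,H_j,s_{ij}\}$. The larger of the sets $N_i(r),N_j(r)$ has more than $r^{-p}\max\{E_i,E_j\}$ elements. So one of its elements $l$ satisfies $|\Delta_{il}|^p+|\Delta_{jl}|^p<2r^p$. The triangle inequality through $x_l$ gives $\|x_i-x_j\|\le Cr$. Therefore
$$\|x_i-x_j\|\le C_3L_{ij},\qquad L_{ij}:=s_{ij}+H_i+H_j. \tag{6.2}$$

Define points $w_i$ coordinatewise by $w_{i,a}:=\min_j\{x_{j,a}+C_3(H_j+s_{ij})\}$. By (6.2),
$$\|w_i-x_i\|\le CH_i,\qquad\|w_i-w_j\|\le Cs_{ij}.$$
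For $i\in v$, set $x_i^v:=x_i$ if $H_i\le s_v$, and $x_i^v:=w_i$ otherwise. Then $\|x_i^v-w_i\|\le Cs_v$. In particular, $x^v$ has diameter at most $Cs_v$.

**Step 2: choosing budgets.** For an internal node $v$, define
$$\bar e_v:=s_v^{-p}\sum_{i,j\in v}\big|\|x_i^v-x_j^v\|^2-s_{ij}^2\big|^p+|v|s_v^p\,\big|\{i\in v:H_i>s_v\}\big|+M^{-30},$$
$$\hat e_v:=\bar e_v+\sum_{(i,j)\in A\times B}\Big(|a_{ij}|^p+H_i^p\mathbf 1(H_i>s_v)+H_j^p\mathbf 1(H_j>s_v)\Big).$$
Since $s_v\ge cM^{-10}$, we have $\bar e_v\le C|v|^2s_v^p$. We claim that $\sum_v\hat e_v\le C\mathcal E$ for every realization of the tree.

- A pair with $H_i,H_j\le s_v$ has $L_{ij}\le Cs_v$. It contributes at most $C|\Delta_{ij}|^p(L_{ij}/s_v)^p$ to the first term of $\bar e_v$. These contributions sum over $v$ to at most $C|\Delta_{ij}|^p$.
- Every other pair contributes at most $Cs_v^p$, so these pairs are dominated by the second term.
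- By (6.1), the total contribution of $i$ to the second term is at most $C|N_i(H_i)|H_i^p\le CE_i$.
- Each pair lies in $A\times B$ for only one node. By (6.1) again, the remaining terms sum to at most $S(z)+\sum_iE_i$.

Let $e_v$ be $\sum_u4^{-{\rm dist}(u,v)}\hat e_u$ rounded up to a power of two, where the sum is over internal nodes and distance is measured in the tree. The tree has maximum degree three. Hence
$$e_v\ge\hat e_v,\qquad\sum_ve_v\le C\mathcal E, \tag{6.3}$$
and adjacent budgets differ by a factor of at most four. These budgets are admissible.

**Step 3: choosing frames.** Let $h_v\in\mathbb G$ minimize $Q_v(x^v,\cdot)$, with a fixed rule for ties. This motion depends on the box $v$ but not on its cut. Lemma 7.2 and the fineness of $\mathbb G$ give
$$Q_v(x^v,h_v)\le Cs_v^p\bar e_v\le Cs_v^pf_v.$$

We construct, from the root downward, admissible frames satisfying
$$Q_v(g_v,h_v)\le s_v^pf_v. \tag{6.4}$$
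First note what (6.4) implies. By Lemma 7.1(c), $Q_v(x^v,g_v)\le Cs_v^pf_v\le C|v|^2s_v^{2p}$. Thus some distance $\|x_i^v-g_vz_j\|$ is at most $Cs_v$. Both configurations have diameter at most $Cs_v$, so
$$\|x_i^v-g_vz_j\|\le Ks_v\quad\text{for all }i,j\in v. \tag{6.5}$$
This fixes $K$.

At the root, take $g_v=h_v$. Now let $v$ have parent $u$. By (6.5) at $u$, every summand of $Q_v(x^v,g_u)$ is at most $Cs_v^{2p}$. The rows $i$ with $H_i\le s_v$ have $x_i^v=x_i^u$, so together they contribute at most $Q_u(x^u,g_u)\le Cs_v^pe_v$. The other rows contribute at most $Cs_v^p\bar e_v$. Hence $Q_v(x^v,g_u)\le Cs_v^pf_v$.

By Lemma 7.1(d), $h_v$ belongs to the set (3.5) for a suitable constant $C_2$. Maximality of the admissible set now provides a frame satisfying (6.4).

By (6.5), $x_i$ can be an outlier at $v$ only when $H_i>s_v$. In that case $\|x_i-g_vz_i\|\le CH_i$. The definitions of $T$ and $\hat e_v$ therefore give
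$$T(x_A)+T(x_B)\le C_1e_v,$$
which fixes $C_1\ge1$.

**Step 4: analyzing the recursion.** Consider any state at $v$ whose frames and budgets are those chosen above. Its fields and coefficients may be arbitrary. We show by induction that the output $y$ satisfies
$$S_v(y)+U(y)\le S_v(x)+U(x)+{\rm Err}_v. \tag{6.6}$$
Here ${\rm Err}_v$ is the sum, over the internal nodes $u$ of the subtree at $v$, of
$$5\eta C_1e_u+U_u^{\rm c}(x)+C\sum_{{\rm close\ at}\ u}|a_{ij}|^p,$$
plus twice the right side of (3.4) for every compression performed below $v$. The claim is clear at a leaf.

At an internal node, consider the candidates that use $(g_v,e_v)$, and write $e=C_1e_v$. Let $J_A$ be $S_A$ plus the part of $U+U^{\rm f}+U^{\rm c}$ belonging to $A$, and define $J_B$ likewise. For any choice $\psi_A=\phi_A+\lambda_AT$, the induction hypothesis gives
$$J_A(y_A)+\psi_A(y_A)\le J_A(x_A)+\psi_A(x_A)+{\rm Err}'_A.$$
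Here ${\rm Err}_A'$ is ${\rm Err}_A$, increased by twice the bound (3.4) if the state of $A$ was compressed. The same holds for $B$. If $v$ has only one child, (6.6) follows at once.

Otherwise, choose $\psi_A$ from Lemma 3.2 with the opposite side fixed at $x_B$. The resulting output $y_A$ satisfies
$$J_A(y_A)+I(y_A,x_B)+\tfrac\eta2T(y_A)\le J_A(x_A)+I(x_A,x_B)+3\eta e+{\rm Err}'_A.$$
Next choose $\psi_B$ with the opposite side fixed at this $y_A$. Then
$$J_B(y_B)+I(y_A,y_B)\le J_B(x_B)+I(y_A,x_B)+2\eta e+\tfrac\eta2T(y_A)+{\rm Err}'_B.$$
Adding the two inequalities cancels $I(y_A,x_B)$ and $T(y_A)$. By Lemma 3.1,
$$S_v(y)+U(y)\le J_A(y_A)+J_B(y_B)+I(y_A,y_B)+C\sum\nolimits_{\rm close}|a_{ij}|^p.$$
Since the loss of close pairs is nonnegative,
$$J_A(x_A)+J_B(x_B)+I(x_A,x_B)\le S_v(x)+U(x)+U^{\rm c}(x).$$
Thus one candidate satisfies (6.6), and so does the best candidate.

**Step 5: bounding the expected error.** Each pair consisting of a node and one of its points takes part in at most one compression. Also, $\sum_{i\in v}\mu_i\le C$. By (6.3), the compression errors and the terms $5\eta C_1e_u$ sum to at most $C\eta\mathcal E$.

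A box containing $i$ and $j$ separates them with probability at most $6s_{ij}/s_v$. Summing over the boxes with $s_v>s_{ij}/\eta$ shows that a given pair becomes close with probability at most $C\eta$. The terms $|a_{ij}|^p$ therefore have expected total at most $C\eta S(z)$.

If $T_i^1(x_i)\ne0$, then $T_i^1\le CH_i^p$, and all close partners of $i$ at that node lie in $N_i(H_i)$. Hence the terms $n_iT_i^1$ have expected total at most $C\eta\sum_iE_i$.

It remains to treat the terms $\beta_iT_i^0$. Define
$$V_{v,i}:=\begin{cases}s_v^{-p}Q_i(x_i,h_v),&H_i\le s_v,\\ |v|s_v^p,&H_i>s_v.\end{cases}$$
These numbers are determined before $v$ is cut, and $\sum_iV_{v,i}\le C\bar e_v$. Lemma 7.1(c) and (6.4) give
$$T_i^0(x_i)\le C(V_{v,i}+\nu_ie_v).$$
The density bound on the cut and a dyadic summation of (3.2) give, respectively,
$$\mathbb E[\beta_i\mid\text{box }v]\le C\eta^{1-p/2},\qquad\sum_{i\in v}\nu_i\beta_i\le C\eta^{1-p/2}.$$
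The second inequality is deterministic, so it does not matter that $e_v$ depends on the cut. Summing over $v$, we conclude that $\mathbb E\,{\rm Err}_{\rm root}\le C\eta^{1-p/2}\mathcal E$. At the root $U=0$, and (6.6) yields the stated bound.

**Step 6: counting states.** The root has $M^C$ choices of frame and budget. Every further level has at most $C$ choices of frame, budget and coefficient. Completed groups of fields take one bit per level, and the unfinished group takes at most $bL$ bits. Since the depth is at most $C\log M$, each node has at most $2^{bL}M^C$ states. There are at most $M^C$ nodes, and each state is processed in time $2^{\eta^{-C}}M^C$. ∎

### 6.2 Proofs of Theorem 4.2 and Corollary 4.3

Start from $z^0=0$. Apply Theorem 4.1 repeatedly, always retaining the better configuration. Choose $\eta$ so that $C\eta^{1-p/2}\le\varepsilon':=\varepsilon/12$, and take $M\ge12/\delta$. Then
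$$\mathbb ES(z^{t+1})\le(1+\varepsilon'){\rm OPT}+\varepsilon'\,\mathbb ES(z^t)+1/M.$$
After $O(\log M)$ rounds, the nonnegative variable $S(z^t)-{\rm OPT}$ has expectation at most $3\varepsilon'{\rm OPT}+3/M$. Markov's inequality proves Theorem 4.2.

For the corollary, put $d_{ii}=0$ and form the matrix $G_{ij}=(d_{1i}^2+d_{1j}^2-d_{ij}^2)/2$. If $G$ is positive semidefinite of rank at most $k$, factoring it gives an exact embedding.

Otherwise, $G$ has a nonzero minor of order $k+1$ or a negative principal minor of order at most $k$. This minor has absolute value at least $2^{-k-1}$. For the distances of any configuration in $\mathbb R^k$, the corresponding minor is zero or nonnegative, respectively. The minor is a polynomial of degree at most $2k+2$ in the distances, so some distance has error at least $cW^{-2k-1}$.

Hence ${\rm OPT}\ge cW^{-p(2k+1)}$. Apply Theorem 4.2 with accuracy $\varepsilon/2$ and $\delta=c\varepsilon W^{-p(2k+2)}$. ∎

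### 6.3 Proof of Lemma 3.1

Let $y_i':=gz_i$ if $y_i$ is an outlier, and $y_i':=y_i$ otherwise. Lemma 7.1(b) gives
$$\big|\|y_i'-y_j'\|-s_{ij}\big|^p\le s_{ij}^{-p}\big|\|y_i'-y_j'\|^2-s_{ij}^2\big|^p\le C(s/s_{ij})^p\big(\nu_jT_i^0+\nu_iT_j^0\big).$$
If $i$ and $j$ lie on opposite sides of the cut, then $\alpha_i,\alpha_j\le s_{ij}$. Group the close partners $j$ of $i$ by dyadic ranges $s_{ij}\in(r/2,r]$. By (3.2),
$$\sum_j\nu_j(s/s_{ij})^p\le C\,\mathbf 1(\alpha_i<\eta s)\sum_{\text{dyadic }r\in[\alpha_i,\,s]}(s/r)^{p-1}\le C\beta_i,$$
because $p-1\le p/2$. Finally,
$$c_{ij}(y_i,y_j)\le C\Big(\big|\|y_i'-y_j'\|-s_{ij}\big|^p+T_i^1+T_j^1+|a_{ij}|^p\Big).$$
Summing over the close pairs completes the proof. ∎

### 6.4 Proof of Lemma 3.2

By a change of coordinates, assume that $g$ is the identity. We write $C_\eta$ for quantities bounded by $\eta^{-C}$. All pairs in this proof are far pairs. Set
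$$\tau_i:=\Big(\frac{T_i}{\mu_ie}\Big)^{1/p},\qquad\kappa_{ij}:=(\mu_i\mu_je)^{1/p},\qquad\theta_{ij}:=\frac{|a_{ij}|}{\kappa_{ij}}.$$
Then $\sum\mu_i\mu_j\theta_{ij}^p\le1$, and $\sum_i\mu_i\le C$ on each side.

**Step 1: bounding the interaction.** Write $\|y_i-y_j\|-s_{ij}=F+G+R$, where
$$F:=\|y_i-z_j\|-s_{ij},\qquad G:=\|z_i-y_j\|-s_{ij}.$$
If $y_i$ is not an outlier, (3.1) gives $|F|^p\le\eta^{-p}\nu_jT_i$. If it is an outlier, then $|F|^p\le\|\delta_i\|^p\le\mu_jT_i$. The bounds for $G$ are symmetric.

Put $\bar\delta_i:=\min\{\|\delta_i\|,Ks\}$. Lemma 7.1(a) for non-outliers, and $\nu_i\ge1/|v|$ for outliers, give
$$\bar\delta_i^{2p}\le Cs^p\mu_iT_i. \tag{6.7}$$
The triangle inequality gives $|R|\le2\min\{\|\delta_i\|,\|\delta_j\|\}$. We also have $|R|\le8\|\delta_i\|\|\delta_j\|/s_{ij}$. Indeed, this follows from the Hessian of the norm if both displacements are at most $s_{ij}/4$, and from the preceding bound otherwise.

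Consequently, $|R|\le C_\eta\bar\delta_i\bar\delta_j/s$ unless both points are outliers. If both are outliers, then
$$|R|^p\le C(\|\delta_i\|\|\delta_j\|)^{p/2}\le C\big(T_iT_j/(|A||B|)\big)^{1/2}.$$
In all cases,
$$|F|\le C_\eta\kappa_{ij}\tau_i,\qquad|G|\le C_\eta\kappa_{ij}\tau_j,\qquad|R|\le C_\eta\kappa_{ij}\sqrt{\tau_i\tau_j}. \tag{6.8}$$

The derivative of $|t|^p$ changes by at most $C|G|^{p-1}$ under a shift by $G$. So its mixed second difference with increments $F,G$ is at most $C|F||G|^{p-1}$. By symmetry, it is at most $C|FG|^{p/2}$. Including $R$ changes the loss by at most $C|R|(|F|+|G|+|R|+|a_{ij}|)^{p-1}$. Therefore
$$|I_{ij}|\le C_\eta\,\mu_i\mu_je\,\sqrt{\tau_i\tau_j}\,(\tau_i+\tau_j+\theta_{ij})^{p-1}. \tag{6.9}$$

**Step 2: the case of large $T(y_A)$.** Young's inequality applied to (6.9) gives, for some $\Lambda_0\le C_\eta$,
$$|I(y_A,y_B)|\le\tfrac\eta8T(y_A)+\Lambda_0\big(e+T(y_B)\big).$$
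Put $\lambda_1:=\Lambda_0+\eta$. If $T(y_A)\ge16\lambda_1e/\eta$, then (3.3) holds with $\phi=0$ and $\lambda=\lambda_1$. We include the zero field in the list.

Assume from now on that $T(y_A)<16\lambda_1e/\eta$. It suffices to find a listed field with
$$|I(y_A,y_B)-\phi(y_B)|\le\tfrac\eta4\big(e+T(y_B)\big)\quad\text{for all }y_B\in\mathbb Y^B. \tag{6.10}$$
Applying (6.10) to $y_B$ and to $x_B$ then gives (3.3) with $\lambda=\eta$.

**Step 3: discarding large deviations.** Let $\gamma_i$ be the coefficient vector, in the basis $f$, of the affine function
$$\ell_i(\cdot):=\|y_i-\cdot\|^2-\|z_i-\cdot\|^2.$$
Then $|\gamma_i|^p\le Q_i\le C|\gamma_i|^p$, and $\gamma_i$ is an affine function of $(y_i,\|y_i\|^2)$.

Fix $\Lambda\ge1$. Call a non-outlier *tame* if $\|\gamma_i\|_\infty\le\Lambda s(\mu_ie)^{1/p}$, and call an outlier tame if $\tau_i\le\Lambda$. Tame points have $\tau_i\le C\Lambda$, and all other points have $\tau_i>\Lambda$.

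Put $X^p:=T(y_A)/e\le C_\eta$ and $Y^p:=T(y_B)/e$. We have
$$\sum_{i\in A}\mu_i\tau_i^{p/2}\mathbf 1(\tau_i>\Lambda)\le\Lambda^{-p/2}X^p,\qquad\sum_{j\in B}\mu_j\tau_j^{p/2}\le CY^{p/2},$$
and similarly with the sides exchanged. By (6.9) and Hölder's inequality, the pairs with a point that is not tame contribute at most
$$C_\eta e\,\Lambda^{-1/2}\big(XY^{1/2}+X^{1/2}Y\big)(1+X^p+Y^p)^{(p-1)/p}\le C_\eta\Lambda^{-1/2}\big(e+T(y_B)\big).$$
Choose $\Lambda\le C_\eta$ so that this is at most $\frac\eta8(e+T(y_B))$.

**Step 4: dividing the tame points into classes.** By (6.7), a tame point satisfies
$$\bar\delta_i\le\rho_i:=\min\big\{Ks,\ C\sqrt{\Lambda s}\,(\mu_i^2e)^{1/(2p)}\big\}.$$
Note that $\rho_i\rho_j/s\le C\Lambda\kappa_{ij}$.

Fix a small $\xi>0$. For $i\in A$, classify the tame non-outliers by a grid of mesh $\xi\rho_i$ for $\delta_i$ and a grid of mesh $\xi s(\mu_ie)^{1/p}$ for $\gamma_i$. Classify the tame outliers by a grid of mesh $\xi(\mu_ie/|B|)^{1/p}$ for $\delta_i$. Treat $B$ symmetrically. Each index has at most $(C\Lambda/\xi)^C$ classes, cut out by at most that many spheres and hyperplanes.

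Let $y_i,y_i'$ belong to one class, and let $y_j$ be any tame point, possibly $z_j$. We claim that
$$\big|\|y_i-y_j\|-\|y_i'-y_j\|\big|\le C_\eta\xi\kappa_{ij}. \tag{6.11}$$
If $y_i$ is an outlier, this follows from $\|y_i-y_i'\|\le C\xi\kappa_{ij}$. Otherwise $\|y_i-y_i'\|\le C\xi\rho_i$, and there are three cases.

- If $y_j$ is an outlier, then $\rho_j=Ks$, so $\rho_i\le C\Lambda\kappa_{ij}$.
- If $\|y_i-y_j\|<\eta s/2$, then $|F+G+R|\ge\eta s/2$. By (6.8), $\rho_i\le Ks\le C_\eta\kappa_{ij}$.
- In the remaining case, use
$$\|y_i-y_j\|^2-\|y_i'-y_j\|^2=(\ell_i-\ell_i')(z_j)-2\langle y_i-y_i',\delta_j\rangle.$$
The right side has absolute value at most $C\xi(s\kappa_{ij}+\rho_i\rho_j)$. Divide by the sum of the two distances, which is at least $\eta s/2$.

This proves (6.11). Choose a representative grid point in each class that meets $\mathbb Y$. Replacing the tame points by their representatives changes the total interaction by at most
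$$C_\eta\xi e\sum\mu_i\mu_j(1+\theta_{ij})^{p-1}\le C_\eta\xi e.$$
Choose $\xi\ge\eta^C$ so that this is at most $\eta e/16$.

**Step 5: constructing the list.** Let $u_A$ have entry $\sqrt{\mu_i}$ at the position $(i,\text{class of }y_i)$ for each tame $y_i$, and zeros elsewhere. Define $u_B$ likewise. Both vectors have norm at most $C$. The interaction of the representatives equals $e\,u_A^\top\Xi u_B$ for a known matrix $\Xi$. Since $2p-2\le p$, inequality (6.9) gives
$$\|\Xi\|_{\rm F}^2\le C_\eta\sum\mu_i\mu_j(1+\theta_{ij})^{2p-2}\le C_\eta.$$

Delete the singular values of $\Xi$ below $c\eta$. The remaining matrix has rank at most $C_\eta$. A $c\eta$-net of a ball of radius $C_\eta$ in its row space has at most $2^{C_\eta}$ members. Some member $\omega$ satisfies $|\Xi^\top u_A-\omega|\le Cc\eta$.

Each member defines a field: set $\phi_j(y_j):=e\sqrt{\mu_j}\,\omega_{j,{\rm class}(y_j)}$ on tame points, and zero elsewhere. Finally, replace by zero every entry of $\omega$ whose absolute value exceeds $b\sqrt{\mu_j}$. This changes $\phi$ by at most $e|\omega|^2/b$. For small $c$ and large $b\le\eta^{-C}$, the errors in this step total at most $\eta e/16$. Both (a) and (6.10) follow. ∎

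### 6.5 Proof of Lemma 3.3

Put
$$m_i:=\sum_t\mu_{t,i}e_t,\qquad\pi_t:=\max_{i\in w}\frac{\mu_{t,i}e_t}{m_i},\qquad\Pi:=\sum_t\pi_t.$$
Indices with $m_i=0$ or $\pi_t=0$ can be omitted.

We first show that $\Pi\le C$. By the definition of $\mu$, we have $\mu_{t,i}e_t=N_t(1,z_i)^p$ for a seminorm $N_t$ on $\mathbb R^{k+1}$. Let $N:=(\sum_tN_t^p)^{1/p}$. Modulo its kernel, $N$ has an Auerbach basis $(u_a)$: these vectors have norm one, and every $u$ has coordinates at most $N(u)$ in absolute value. Hence
$$N_t(u)^p\le C\,N(u)^p\sum_aN_t(u_a)^p.$$
So $\pi_t\le C\sum_aN_t(u_a)^p$, and summing over $t$ gives $\Pi\le C$.

Now fix the fields. Draw $t_1,\dots,t_q$ independently with probabilities $\pi_t/\Pi$, and set
$$\chi:=\frac1q\sum_{r=1}^q\frac{\Pi}{\pi_{t_r}}\phi_{t_r}.$$
At each index $i$, this is an unbiased estimate of $\sum_t\phi_{t,i}$, and its terms are bounded by $Cbm_i$. Under the lifting $y\mapsto(y,\|y\|^2)$, the at most $bL$ surfaces defining the $\phi_{t,i}$ become hyperplanes. They determine at most $(CbL)^{k+1}$ cells. Hoeffding's inequality and a union bound give
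$$\mathbb E\sup_{y_i}\Big|\chi_i-\sum_t\phi_{t,i}\Big|\le Cbm_i\sqrt{\log(2bL)/q}.$$

For $q=\lceil Cb^2\eta^{-2}\log(2bL)\rceil$, summing over $i$ shows that some outcome satisfies (3.4). Over all choices of fields, there are at most $(L2^b)^q$ possible functions $\chi$. This is at most $2^L$ when $L$ is a sufficiently large fixed power of $1/\eta$. ∎

### 6.6 Proof of Theorem 5.1

Ignore isolated vertices. Put $m:=2^\ell$ and $n_0:=DNm$.

**Step 1: drawing the graph.** Choose independent uniform points in $[0,1]^3\subset\mathbb R^{k-1}$, one point $c_u$ for each vertex and one point $c_e$ for each edge. For each incidence $(u,e)$, form the *arm*
$$\{c_e+(a/m)(c_u-c_e):\ 1\le a<m\}.$$
The arms of $u$ form its *star*. Denote all the resulting points by $t_i$, and put $r_{ij}:=\|t_i-t_j\|$. There are at most $n_0$ points.

If $\zeta$ is uniform in the cube, then $\mathbb E\|\lambda\zeta+y\|^{-2}\le C\lambda^{-2}$ for all $y$ and all $\lambda>0$. Thus $\mathbb Er_{ij}^{-2}\le C$ for points in different stars that belong to different edges. For the $a$-th and $b$-th points on the two arms of one edge, $\mathbb Er_{ij}^{-2}\le Cm^2/(a+b)^2$. Similarly, $\mathbb P(r_{ij}<r)\le C(mr)^3$ for all distinct points.

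Since $\ell\le N$, with probability at least $0.9$ we have
$$\min r_{ij}\ge n_0^{-3},\qquad m^{-2}\sum_{\text{different stars}}r_{ij}^{-2}\le CN^2. \tag{6.12}$$
Assume (6.12) from now on.

**Step 2: encoding the cut by signs.** Let $h:=n_0^{-4}$, and consider the configurations $(t_i,\sigma_ih)$ with $\sigma_i=\pm1$. Their distances are $r_{ij}+u_{ij}-\sigma_i\sigma_ju_{ij}$, where
$$u_{ij}:=\tfrac12\Big(\sqrt{r_{ij}^2+4h^2}-r_{ij}\Big)\in\Big[\frac{h^2}{2r_{ij}},\frac{h^2}{r_{ij}}\Big].$$
Set $d_{ij}:=r_{ij}+u_{ij}-\theta_{ij}u_{ij}$. The loss of the pair is then $u_{ij}^2(\sigma_i\sigma_j-\theta_{ij})^2$. We choose $\theta_{ij}$ as follows.

- Within a star, $\theta_{ij}=1$.
- For the $a$-th and $b$-th points on the two arms of an edge, with $a,b\ge m^{3/4}$, set $\theta_{ij}u_{ij}^2=-\kappa h^4m^2/(a+b)^2$. Here $\kappa\le1/12$ is a small constant. Since $r_{ij}\le\sqrt3(a+b)/m$, we have $|\theta_{ij}|\le1$.
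- In all other cases, $\theta_{ij}=0$.

In units of $h^4m^2$, the loss is
$$\Phi(\sigma)=\Phi_0+\sum_{\substack{\text{same star}\\ \sigma_i\ne\sigma_j}}\frac{4u_{ij}^2}{h^4m^2}+2\kappa\sum_{e}\ \sum_{a,b\ge m^{3/4}}\frac{\sigma_{e,a}\sigma'_{e,b}}{(a+b)^2}.$$
Here $\Phi_0$ is known, and $\sigma_{e,\cdot},\sigma'_{e,\cdot}$ are the signs on the two arms of $e$. Taking all signs equal and using (6.12) gives $\min\Phi\le CN^2$. Put
$$Z:=\sum_{m^{3/4}\le a,b<m}(a+b)^{-2}\asymp\ell.$$

One arm, or the union of two arms of a star, is a sequence with consecutive distances at most $4/m$. Suppose such a sequence has at least $\sqrt m$ points of each sign. By Lemma 7.4, the internal loss of the star is then at least $c\ell$. Making that star constant removes this loss and increases the edge terms by at most $4\kappa DZ$. For small $\kappa$, this lowers $\Phi$.

Hence, at a minimizer, all but $D\sqrt m$ points of each star share one sign. Changing these exceptional signs affects the edge terms by at most $Cm^{-1/4}$ per star. Writing $n_E$ for the number of edges, we obtain
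$$\min\Phi=\Phi_0+2\kappa Z\,(n_E-2\,{\rm MaxCut})+O(Nm^{-1/4}). \tag{6.13}$$

**Step 3: forcing the sign configurations.** Add $q:=n_0^{80}$ copies of each of $k$ *anchors*, namely the origin and the first $k-1$ coordinate vectors of $\mathbb R^k$. Give every pair involving an anchor its exact distance in the configurations of Step 2. This distance does not depend on $\sigma$. Thus
$${\rm OPT}\le h^4m^2\min\Phi<1.$$

Consider any configuration with loss at most one. By averaging, we can select one copy of each anchor so that the total squared error, among these copies and between them and the other original points, is at most $2/q$. After a motion, the selected copies lie in $\mathbb R^{k-1}\times\{0\}$, within $Cq^{-1/2}$ of their intended positions.

Differences of squared distances to these copies determine the first $k-1$ coordinates of each original point to within $Cq^{-1/2}$. They also show that the square of its last coordinate is within $Cq^{-1/2}$ of $h^2$. Each original point is therefore within $Cq^{-1/4}$ of $(t_i,h)$ or $(t_i,-h)$. It follows that
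$${\rm OPT}\ge h^4m^2\min\Phi-Cn_0^2q^{-1/4}=h^4m^2\big(\min\Phi-o(1)\big).$$

**Step 4: concluding.** The total number of points satisfies $q\le n\le2^{C\ell}$. Round each dissimilarity to a multiple of $n^{-3}$. This changes the square root of any loss by at most $n^{-2}$, which is negligible in our units. Multiplying by $n^3$ makes the entries integers.

An approximation with relative error $\varepsilon$ determines $\min\Phi$ to within $C\varepsilon N^2+o(1)$. By (6.13), it determines the maximum cut to within $C\varepsilon N^2/\ell+o(N)$. This is at most $\gamma N$ when $\varepsilon=c\ell/N$. ∎

### 6.7 Proof of Corollary 5.2

Dinur (2007) maps a 3SAT formula of size $N$, in polynomial time, to a constant-gap instance of size $N\,{\rm polylog}\,N$. The reductions of Papadimitriou and Yannakakis (1991) map constant-gap 3SAT to constant-gap Max-Cut on bounded-degree graphs, with a linear increase in size. Parallel edges cause no difficulty in Theorem 5.1. So satisfiability is decided by estimating a maximum cut to within $\gamma N'$, where the graph has $N'=N\,{\rm polylog}\,N$ vertices.

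For (a), apply Theorem 5.1 with $\ell=\lceil(N')^{1-2\beta}\rceil$. Then $1/\varepsilon=O((N')^{2\beta})$. For sufficiently small $\beta$, the total time is $2^{O(\ell)}\le2^{O(N^{1-\beta})}$.

For (b), start from a constant-gap instance of linear size, and take $\ell=\lceil\theta N'\rceil$ for a fixed $\theta>0$. Now $\varepsilon$ can be taken constant, and the total time is $O(2^{C\theta N'})$ with $C$ independent of $\theta$. Since $\theta$ is arbitrary, the hypothesis fails. ∎

## 7 Technical Lemmas

Lemmas 7.1–7.3 concern a fixed internal node $v$.

**Lemma 7.1.** *For all $i,j\in v$, all configurations $y,y'$ and all motions $g,g'$:*

*(a) $\|y_i-gz_i\|^{2p}\le\nu_iQ_i(y_i,g)$.*

*(b) $\big|\|y_i-y_j'\|^2-s_{ij}^2\big|^p\le C\big(\nu_jQ_i(y_i,g)+\nu_iQ_j(y_j',g)\big)$.*

*(c) $Q_i(y_i,g')\le C\big(Q_i(y_i,g)+\nu_iQ_v(g,g')\big)$.*

*(d) $Q_v(g,g')\le C\big(Q_v(y,g)+Q_v(y,g')\big)$.*

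*Proof.* The function $\zeta\mapsto\|y_i-g\zeta\|^2-\|z_i-\zeta\|^2$ is affine. Its value at $z_i$ is $\|y_i-gz_i\|^2$, so (3.1) gives (a). By (a) and the arithmetic–geometric mean inequality,
$$\|y_i-gz_i\|^p\,\|y_j'-g'z_j\|^p\le\tfrac12\big(\nu_jQ_i(y_i,g)+\nu_iQ_j(y_j',g')\big). \tag{7.1}$$

For (b), apply (1.1) with $(a,b,a',b')=(y_i,y_j',gz_i,gz_j)$. Bound the first two terms by (3.1) and the inner product by (7.1). For (c), take $y'=g'z$ in (b) and sum over $j$. For (d), apply (1.1) with $(gz_i,g'z_j,y_i,y_j)$, use (b) and (7.1), and sum over $i,j$. ∎

The next lemma combines the Procrustes inequality of Tu et al. (2016), in the form used by Ge et al. (2017), with a change of density in the manner of Lewis (1978).

**Lemma 7.2.** *For every $y$, some motion $g$ satisfies*
$$Q_v(y,g)\le C\sum_{i,j\in v}\big|\|y_i-y_j\|^2-s_{ij}^2\big|^p.$$
*This motion maps a point of the convex hull of $\{z_i\}_{i\in v}$ into the convex hull of $\{y_i\}_{i\in v}$.*

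*Proof.* Let $\mathbb V$ be the space of functions on $v$ spanned by the constants, the coordinates of $y_i$ and $z_i$, and $\|y_i\|^2$ and $\|z_i\|^2$. Take a basis $f$ of $\mathbb V$ as in (1.2), and put $\lambda_i:=|f(i)|^{p-2}$.

Consider $G=\sum\gamma_{ab}f_a\otimes f_b$. Applying (1.2) in each variable gives $\|G\|_{\ell_p}\ge c|\gamma|$. The bound $|G_{ij}|\le|\gamma||f(i)||f(j)|$ gives $\sum\lambda_i\lambda_jG_{ij}^2\le C|\gamma|^2$. Hölder's inequality gives
$$\|G\|_{\ell_p}^p\le\Big(\sum\lambda_i\lambda_jG_{ij}^2\Big)^{p/2}\Big(\sum|f(i)|^p|f(j)|^p\Big)^{1-p/2}.$$
So the $\ell_p$ norm and the weighted $\ell_2$ norm are equivalent on $\mathbb V\otimes\mathbb V$. Both arrays in the lemma belong to this space. It suffices to prove the weighted $\ell_2$ version.

Normalize $\sum\lambda_i=1$ and center both configurations at their weighted means. Let $Y$ and $Z$ have rows $\sqrt{\lambda_i}\,y_i$ and $\sqrt{\lambda_i}\,z_i$. Apply an orthogonal map to $z$ so that $Z^\top Y$ is symmetric and positive semidefinite. These operations define $g$.

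Put $P:=(Y-Z)^\top(Y-Z)$, $R:=Z^\top(Y-Z)$ and $\Sigma:=Z^\top Z$. Then $R$ is symmetric and $R+\Sigma\succeq0$. Expanding gives
$$\|YY^\top-ZZ^\top\|_{\rm F}^2=\|P+\sqrt2R\|_{\rm F}^2+(4-2\sqrt2)\,{\rm tr}\big(P(R+\Sigma)\big)+(2\sqrt2-2)\,{\rm tr}(P\Sigma).$$
All three terms are nonnegative.

Let $b_i:=\|y_i\|^2-\|z_i\|^2$. By centering, the weighted mean square of $\|y_i-z_j\|^2-s_{ij}^2$ equals
$$\sum\lambda_ib_i^2+4\,{\rm tr}(P\Sigma).$$
The weighted mean square of $\|y_i-y_j\|^2-s_{ij}^2$ is at least
$$2\sum\lambda_ib_i^2+4\|YY^\top-ZZ^\top\|_{\rm F}^2.$$
The former is at most twice the latter. ∎

**Lemma 7.3.** *Let $r>0$. Suppose that every motion $h$ in a family satisfies $Q_v(h,g)\le C_2r$, and that distinct members satisfy $Q_v(h,h')>r$. Then the size of the family is bounded in terms of $k$, $p$ and $C_2$.*

*Proof.* Put
$$\pi(h):=\big(\|hz_i-gz_j\|^2-s_{ij}^2\big)_{i,j\in v},\qquad\xi(h):=(hz_i-gz_i)_{i\in v}.$$
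The first array is affine in each of $z_i$ and $z_j$, and the second is affine in $z_i$. So both lie in spaces of bounded dimension. Equip the second space with the norm $(\sum_i\|\xi_i\|^p)^{1/p}$. We have $\|\pi(h)\|_p^p\le C_2r$. Lemma 7.1(a) and the Cauchy–Schwarz inequality give $\|\xi(h)\|_p^p\le C\sqrt{C_2r}$.

Applying (1.1) with $(hz_i,h'z_j,h'z_i,gz_j)$ gives
$$Q_v(h,h')\le C\Big(\|\pi(h)-\pi(h')\|_p^p+\|\xi(h)-\xi(h')\|_p^p\,\|\xi(h')\|_p^p\Big).$$
Partition the two norm balls into boundedly many sets, each with diameter a sufficiently small fraction of the radius. Two motions assigned to the same pair of sets satisfy $Q_v(h,h')\le r$. Hence each pair of sets receives at most one member of the family. ∎

**Lemma 7.4.** *If a finite sign sequence has at least $q\ge4$ entries of each sign, then*
$$\sum_{a<b:\ \sigma_a\ne\sigma_b}(b-a)^{-2}\ge c\log q.$$

*Proof.* Let $l\in[2,q]$ be a power of two, and consider windows of $2l$ consecutive entries. If some window has at least $l/2$ entries of each sign, it contains at least $l^2/4$ pairs of opposite sign.

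Otherwise, sliding the window one position at a time shows that the same sign is rare in every window. Each of the at least $l$ entries of that sign then shares a window with at least $l$ opposite entries.

In either case, at least $l^2/4$ opposite pairs lie at distance less than $2l$. Multiply by $l^{-2}$ and sum over $l$. A pair at distance $t$ receives total weight at most $C/t^2$, which proves the lemma. ∎
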